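# Steady Ricci breathers and non-gradient steady Ricci solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perelman proved that a steady Ricci breather on a closed manifold is a gradient soliton. We show that this fails for complete flows with bounded curvature in every dimension $n\ge6$. There are steady breathers that are not solitons, and there are steady solitons that are not gradient. For $n\ge8$ the examples can be taken $\kappa$-noncollapsed at all scales. The same construction gives families of eternal Ricci flows on which time translation acts as a full shift.

## 1. Introduction

A complete Ricci flow $\partial_tg=-2\operatorname{Ric}(g)$ is a *breather* if $g(t_2)=c\,\Phi^*g(t_1)$ for some $t_1<t_2$, some $c>0$ and some diffeomorphism $\Phi$. It is *shrinking*, *steady* or *expanding* according as $c<1$, $c=1$ or $c>1$. It is *trivial* if all its time slices agree up to diffeomorphism and scaling.

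A *steady soliton* is a metric with $2\operatorname{Ric}(g)=\mathcal L_Yg$ for some vector field $Y$. We call it *non-gradient* if there is no function $F$ at all with $\operatorname{Ric}(g)=\nabla^2F$. Thus adding a Killing field to the field of a gradient soliton does not give a non-gradient soliton.

Perelman [P] proved that every breather on a closed manifold is a gradient soliton. It is natural to ask how much of this survives on complete noncompact manifolds; see the introductions of [Zq] and [CZ2]. The best previous results are as follows.

* **Shrinking case.** Shrinking solitons with bounded curvature are gradient (Naber [N]). Shrinking breathers with Ricci curvature bounded below are gradient solitons (Cheng–Zhang [CZ1], after Lu–Zheng [LZ] and Y. Zhang [Zy]).
* **Expanding case.** Rigidity holds under curvature positivity [CZ2], but fails in general. Non-gradient expanders were found by Lauret, Baird–Danielo and Lott [La, BD, Lo]. Nontrivial expanding breathers were found by Topping [T], and irreducible Kähler ones by L. Chen [Ch]. Deruelle–Ozuch–Schulze [DOS] recently constructed non-self-similar flows out of cones from unstable expanders.
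* **Steady case.** Rigidity is known under extra hypotheses. Q. S. Zhang [Zq] assumes conditions at infinity, such as asymptotic flatness with positive scalar curvature. Hamilton's theorem on eternal flows [H1] assumes curvature positivity and that the scalar curvature attains its space-time maximum. To my knowledge, neither a nontrivial complete steady breather nor a complete non-gradient steady soliton was known in any dimension.

We show that both exist.

**Theorem A.** *For every $n\ge6$ there are a complete Ricci flow $g(t)$, $t\in\mathbb R$, on $M=\mathbb R^{n-2}\times S^2$, a number $T>0$ and a diffeomorphism $\Phi$ such that:*

1. *$g(t+T)=\Phi^*g(t)$ for all $t$;*
2. *$g(0)$ and $g(3T/4)$ are not isometric, even after scaling;*
3. *$|\operatorname{Rm}|$ is bounded on $M\times\mathbb R$ and attains its maximum.*

**Theorem B.** *For every $n\ge6$, the manifold $\mathbb R^{n-2}\times S^2$ carries a complete non-gradient steady Ricci soliton with bounded curvature and complete soliton vector field.*

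Let $\tau$ denote the shift of sequences, $(\tau a)_j=a_{j+1}$.

**Theorem C.** *Let $n\ge6$, $m\ge2$ and $T_0=80\pi$. There are complete eternal Ricci flows $g_a$ on $\mathbb R^{n-2}\times S^2$, indexed by $a\in\{0,\dots,m-1\}^{\mathbb Z}$, with uniformly bounded curvature and the following properties.*

1. *The map $a\mapsto g_a$ is continuous into $C^\infty_{\rm loc}$. The flows $g_a(\cdot+T_0)$ and $g_{\tau a}$ differ by a fixed diffeomorphism.*
2. *There are $\varepsilon>0$ and a functional $\Theta$, invariant under diffeomorphisms and scaling, such that $|\Theta(g_a(jT_0))-\varepsilon a_j|\le\varepsilon/3$ for all $a$ and $j$. In particular the flows are pairwise non-isometric.*
3. *One member of the family has every member as a smooth pointed limit of its forward time translates.*

**Addendum.** *For $n\ge8$, the examples in Theorems A, B and C can be chosen $\kappa$-noncollapsed at all scales.*

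After scaling and time translation, the flows in Theorem A are Type II singularity models in the sense of Hamilton's definition [H2, §16]. So that definition, even combined with noncollapsing, does not force a flow to be a steady soliton. We do not claim that these flows arise from singularities on closed manifolds, and we do not treat dimensions below six.

**Method.** The guiding idea comes from Chen [Ch]. The flow of a soliton carries data from spatial infinity into the core. A solution map that is unique, and hence equivariant, turns periodic data into breathers and concatenated data into universal solutions. For an expander, the data are metrics on the asymptotic cone.

A steady soliton has no such initial cone, and diffusion damps an oscillating signal on its way in from infinity. We compensate by taking the product with an unstable Ricci-flat manifold, which amplifies the signal as it travels. The data are then exponentially decaying eternal solutions of a scalar linear equation. Periodic data give Theorem A, rotating data give Theorem B, and concatenated pulses give Theorem C.

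The linear mechanism is related to chaotic drift-diffusion semigroups [DSW] and to entire solutions of the KPP equation [HN]. In dimension six there is a neutral mode, which we treat as in the stability theory of planar fronts [K].

## 2. The background

*Bounded geometry* means positive injectivity radius and bounds on all derivatives of curvature. We write $(\operatorname{Rm}*h)_{ij}=R_{ikjl}h^{kl}$. The sign is such that, if $h$ has eigenvalues $h_i$ in an orthonormal eigenbasis, then
$$\langle \operatorname{Rm}*h,h\rangle=\sum_{i\ne j}\sec_{ij}h_ih_j .$$

### 2.1. The soliton factor

Let $(B^d,g_B)$ be the cigar if $d=2$ and the Bryant soliton if $d\ge3$. We use the following standard facts [C+, Chapter 1].

The metric $g_B=dr^2+\psi(r)^2g_{S^{d-1}}$ on $\mathbb R^d$ is real analytic and has bounded geometry. Its sectional curvature is positive and tends to zero at infinity. There is a radial function $f$, vanishing at the tip $o$, with
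$$\operatorname{Ric}(g_B)=\nabla^2f,\qquad \Delta f=R_B,\qquad R_B+|\nabla f|^2=1. \tag{1}$$
We have $0\le f\le r$ and $f'>0$ for $r>0$. As $r\to\infty$, $f'\to1$ and $\psi'/\psi\to0$. Put $X=\nabla f$.

If $d\ge3$, then $\psi\asymp\sqrt r$ and $R_B\asymp1/r$ for $r\ge1$. If $d=2$, then $B$ is asymptotically cylindrical and, in a complex coordinate $z$,
$$g_B=\frac{4|dz|^2}{1+|z|^2},\qquad R_B=e^{-f}=\frac1{1+|z|^2}\asymp e^{-r},\qquad \int_BR_B=4\pi .$$
In this case the time-$s$ flow of $X$ is $z\mapsto e^{s/2}z$.

### 2.2. The Ricci-flat factor

Let $(N,g_N)$ be one of the following complete Ricci-flat manifolds.

* The Riemannian Schwarzschild metric on $\mathbb R^2\times S^2$,
$$(1-s^{-1})\,d\theta^2+(1-s^{-1})^{-1}ds^2+s^2g_{S^2},\qquad s\ge1,\quad \theta\in\mathbb R/4\pi\mathbb Z.$$
It is asymptotic to $\mathbb R^3\times S^1$. Balls of radius $\sigma\ge1/2$ have volume $\asymp\sigma^3$, uniformly in the centre.
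* Böhm's metric on $\mathbb R^3\times S^2$ [Bö]. Its blow-downs converge smoothly, away from the vertex, to the cone $ds^2+\frac{s^2}3(g_{S^2}+g_{S^2})$.

Both are nonflat, have bounded geometry, and have curvature tending to zero at infinity. **If $d=2$, we always take $N$ to be Schwarzschild.** Fix $y_0\in N$ and put $\rho=1+\operatorname{dist}(y_0,\cdot)$.

Both metrics are known to be unstable [GPY, GHP]. We include a short proof.

**Lemma 1.** *The supremum $\lambda$ of the $L^2$ spectrum of $L_N=\Delta+2\operatorname{Rm}*$ on symmetric 2-tensors is a positive eigenvalue. An eigentensor $k$ is trace-free and divergence-free, and decays exponentially with all derivatives.*

*Proof.* We first find $h\in H^1$ with $I(h)=\int\big(2\langle\operatorname{Rm}*h,h\rangle-|\nabla h|^2\big)>0$.

On Schwarzschild, let $J$ equal the metric on the $(\theta,s)$-plane and minus the metric on $S^2$. These two planes have curvature $s^{-3}$, and the mixed planes have curvature $-s^{-3}/2$. One computes
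$$|J|^2=4,\qquad|\nabla J|^2=16(1-s^{-1})s^{-2},\qquad2\langle\operatorname{Rm}*J,J\rangle=16s^{-3}.$$
Therefore $I(s^{-4}J)$ is a positive multiple of $\int_1^\infty(24s^{-9}-20s^{-8})\,ds=1/7$.

On the cone, let $J$ equal the metric on the first sphere, minus the metric on the second, and zero radially. The sphere planes have curvature $2s^{-2}$, and the planes mixing the two spheres have curvature $-s^{-2}$. Now
$$|J|^2=4,\qquad|\nabla J|^2=8s^{-2},\qquad2\langle\operatorname{Rm}*J,J\rangle=32s^{-2}.$$
So $I(s^{-3/2}\chi(\log s)J)$ is a positive multiple of $\int(\frac{15}4\chi^2-\chi'^2)$, which is positive for a suitable $\chi\in C_c^\infty(\mathbb R)$. Smooth convergence of the blow-downs transfers this test tensor to Böhm's metric.

Thus $\lambda>0$. Since the curvature decays, the essential spectrum lies in $(-\infty,0]$, so $\lambda$ is an eigenvalue. For bounded Lipschitz $\eta$ we have Agmon's identity
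$$\int|\nabla(\eta k)|^2+\eta^2\big(\lambda|k|^2-2\langle\operatorname{Rm}*k,k\rangle\big)=\int|\nabla\eta|^2|k|^2.$$
Take $\eta=\exp(\gamma\min(\rho,j))$ with $\gamma^2=\lambda/4$, and let $j\to\infty$. This gives $e^{\gamma\rho}k\in L^2$, and elliptic estimates give the stated decay.

On a Ricci-flat manifold, $\operatorname{tr}k$ and $\operatorname{div}k$ both solve $\Delta u=\lambda u$. They lie in $L^2$, so they vanish. ∎

From now on we scale $g_N$ so that $\lambda=1/5$. We normalize $k$ by $\max_N\lambda_{\max}(k)=2$, where $\lambda_{\max}$ denotes the largest eigenvalue of a symmetric tensor.

### 2.3. The equation

Let $M=B\times N$ and $\bar g=g_B+g_N$, with points written $(x,y)$. Norms and derivatives refer to $\bar g$ unless stated otherwise. We solve the Ricci–DeTurck equation with drift,
$$\partial_t\tilde g=E(\tilde g):=-2\operatorname{Ric}(\tilde g)+\mathcal L_{X+W(\tilde g)}\tilde g,\qquad W(\tilde g)^l=\tilde g^{ij}(\tilde\Gamma^l_{ij}-\bar\Gamma^l_{ij}). \tag{2}$$
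By (1), $E(\bar g)=0$. The standard formula for the Ricci–DeTurck operator [Sh, §2] gives
$$E(\bar g+h)=Lh+Q(h),\qquad L=\Delta+\nabla_X+2\operatorname{Rm}* .$$
Here the Ricci terms of the Lichnerowicz Laplacian have cancelled the zeroth-order terms of $\mathcal L_Xh$. The remainder has the form
$$Q(h)=\big((\bar g+h)^{ij}-\bar g^{ij}\big)\nabla_i\nabla_jh+A_1(h)*\nabla h*\nabla h+A_2(h)*\operatorname{Rm}*h*h,$$
with $A_1,A_2$ universal and smooth near $0$. So $Q$ is a smooth function of the 2-jet $j^2h=(h,\nabla h,\nabla^2h)$, vanishes to second order at $0$, and obeys bounds that are uniform on $M$.

Fix $\alpha\in(0,1)$. For a positive weight $w$ with $\log w$ Lipschitz, and $j\in\{0,2\}$, put
$$\|h\|_{j,w}=\sup_{(p,t)\in M\times\mathbb R}w(p)^{-1}\|h\|_{C^{j+\alpha,(j+\alpha)/2}(B_1(p)\times[t-1,t])}.$$
The parabolic Hölder norms are defined by covariant derivatives and parallel transport. We use the same notation on $N\times\mathbb R$. Our weights are
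$$w_0=e^{-f/4},\qquad w_1=e^{-f/4}\rho^{-5/2},\qquad w=w_0w_1 .$$
Note that $w\le w_1\le w_0\le1$. All these norms are invariant under $O(d)$ and under time translation.

Let $\mathcal U$ be the space of smooth real functions $U$ on $B\times\mathbb R$ with
$$\partial_tU=\Delta_BU+XU+\tfrac15U,\qquad\|U\|:=\sup e^{f/4}|U|<\infty. \tag{3}$$
By interior estimates, each derivative of $U$ is $O(\|U\|e^{-f/4})$. By Lemma 1,
$$(\partial_t-L)(Uk)=0,\qquad\|Uk\|_{2,w_1}\le C\|U\|. \tag{4}$$

The value $\lambda=1/5$ is chosen between $3/16$ and $1/4$. Because $\lambda>3/16$, the space $\mathcal U$ contains oscillating solutions (Section 5). Their quadratic errors decay like $e^{-f/2}$. Because $\lambda<1/4$, errors with that decay can be corrected, as we show next.

## 3. Linear estimates

By (1),
$$H:=e^{f/2}Le^{-f/2}=\Delta+2\operatorname{Rm}*-\tfrac14(1+R_B).$$
The quadratic form of $-H$ is
$$q(u)=\int_M|\nabla u|^2-2\langle\operatorname{Rm}*u,u\rangle+\tfrac14(1+R_B)|u|^2 .$$

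If $d=2$, let $e_0$ be $e^{-f/2}g_B$ normalized in $L^2(B)$. Let $P$ be the orthogonal projection onto $e_0$ on each fibre $B\times\{y\}$, and put
$$\ell(F)(y,t)=\frac1{8\pi}\int_B\operatorname{tr}_{g_B}F(\cdot,y,t).$$
Then $\ell(R_Bg_B)=1$, and $\ell(F)=0$ if and only if $P(e^{f/2}F)=0$. Also $\|\ell(F)\|_{0,\rho^{-5/2}}\le C\|F\|_{0,w}$.

If $d\ge3$, put $P=0$ and $\ell=0$.

**Lemma 2.** *There is $\delta>0$ such that $q(u)\ge\delta\|u-Pu\|_{L^2}^2$ for all $u\in H^1$.*

*Proof.* The splitting of symmetric tensors into $BB$, mixed and $NN$ parts is parallel and is preserved by $\operatorname{Rm}*$. On mixed tensors $\operatorname{Rm}*$ vanishes, so $q(u)\ge\frac14\|u\|^2$. On $NN$ tensors, the definition of $\lambda$ gives $q(u)\ge(\frac14-\frac15)\|u\|^2$.

For $BB$ tensors, discard the $N$-derivatives and consider the resulting form $q_B$ on one fibre (compare [De]). The function $\zeta=e^{-f/2}$ satisfies $\Delta\zeta=(\frac14-\frac34R_B)\zeta$. Integration by parts gives
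$$q_B(u)=\int_B\zeta^2|\nabla(u/\zeta)|^2+\big(R_B|u|^2-2\langle\operatorname{Rm}*u,u\rangle\big).$$
If $d\ge3$, positive sectional curvature gives, wherever $u\ne0$,
$$2\sum_{i\ne j}\sec_{ij}u_iu_j\le2\sum_i\operatorname{Ric}_{ii}u_i^2<R_B|u|^2.$$
If $d=2$, the last bracket in $q_B$ equals $R_B(u_1-u_2)^2$.

Hence the operator associated with $q_B$ is nonnegative. Its kernel is zero for $d\ge3$ and is $\mathbb Re_0$ for $d=2$. Its essential spectrum lies in $[\frac14,\infty)$, because the curvature of $B$ decays. It therefore has a positive lower bound on the orthogonal complement of its kernel. Now integrate over $N$. ∎

**Lemma 3.** *Suppose $\|F\|_{0,w}<\infty$ and $\ell(F)=0$. Then there is a unique $v$ on $M\times\mathbb R$ with*
$$(\partial_t-L)v=F,\qquad\ell(v)=0,\qquad\|v\|_{2,w}<\infty.$$
*It satisfies $\|v\|_{2,w}\le C\|F\|_{0,w}$.*

*Proof.* With $u=e^{f/2}v$ and $G=e^{f/2}F$, the equation becomes $(\partial_t-H)u=G$. Here $\|G\|_{0,\rho^{-5/2}}\le C\|F\|_{0,w}$.

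First solve it for $t\ge t_0$ with $u(t_0)=0$. By bounded geometry, there is a solution with $u,\nabla u,\nabla^2u$ bounded on finite time intervals. If $d=2$, the function $\int_B\langle u,e_0\rangle$ solves the heat equation on $N$, is bounded on finite time intervals, and vanishes at $t_0$. So $Pu=0$ in all cases.

Fix $p=(x_p,y_p)$. For a small $\gamma>0$, let
$$\eta(x,y)=\exp\big(-\gamma\operatorname{dist}(x,x_p)-\gamma\operatorname{dist}(y,y_p)\big).$$
If $d=2$, then $Pu=0$ gives, on each fibre,
$$\int_B\langle\eta u,e_0\rangle=\int_B\Big\langle\eta u,\Big(1-\frac{\eta(o,y)}{\eta(x,y)}\Big)e_0\Big\rangle .$$
Hence $\|P(\eta u)\|_{L^2}\le\|(e^{\gamma r}-1)e_0\|_{L^2(B)}\|\eta u\|_{L^2}$. The first factor on the right tends to $0$ as $\gamma\to0$. Fix $\gamma$, independent of $p$, such that $\|P(\eta u)\|_{L^2}\le\frac12\|\eta u\|_{L^2}$ and $2\gamma^2\le\delta/4$.

By Lemma 2, with $L^2(M)$ norms,
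$$\frac12\frac d{dt}\|\eta u\|^2=-q(\eta u)+\int|\nabla\eta|^2|u|^2+\int\eta^2\langle G,u\rangle\le-\frac\delta2\|\eta u\|^2+\|\eta G\|\,\|\eta u\|. \tag{5}$$
Volume growth on $M$ is at most Euclidean, and $\rho(y_p)\le\rho(y)(1+\operatorname{dist}(y,y_p))$. So (5) yields
$$\|\eta u(t)\|\le\frac2\delta\sup_s\|\eta G(s)\|\le C\rho(y_p)^{-5/2}\|F\|_{0,w}.$$
Interior $L^2$-to-$L^\infty$ and Schauder estimates give the same bound for the $C^{2+\alpha,1+\alpha/2}$ norm of $u$ on $B_1(p)\times[t-1,t]$ when $t\ge t_0+2$. The constants do not depend on $p$, $t$ or $t_0$. A subsequential limit as $t_0\to-\infty$ is the required solution.

For uniqueness, apply (5) to the difference $u$ of two solutions. It gives $\|\eta u(t)\|\le e^{-\delta(t-s)/2}\|\eta u(s)\|$, and the right side tends to $0$ as $s\to-\infty$. ∎

The next two lemmas handle the kernel. They are needed only for $d=2$, that is, in dimension six.

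**Lemma 4.** *Let $N$ be Schwarzschild and let $b$ be a function with $\|b\|_{0,\rho^{-5/2}}<\infty$. Then*
$$\varphi(\cdot,t)=\int_0^\infty e^{s\Delta_N}b(\cdot,t-s)\,ds$$
*solves $(\partial_t-\Delta_N)\varphi=b$, and*
$$\|\varphi\|_{2,1}+\|d\varphi\|_{0,\rho^{-3/2}}\le C\|b\|_{0,\rho^{-5/2}} .$$
*Here $d\varphi$ is the spatial differential.*

*Proof.* Normalize the norm of $b$ to be $1$. Since $\operatorname{Ric}\ge0$, the heat kernel satisfies the Li–Yau bounds [LY]
$$p_s(y,y')+\sqrt s\,|\nabla_yp_s(y,y')|\le\frac{C}{\operatorname{Vol}B_{\sqrt s}(y)}\,e^{-\operatorname{dist}(y,y')^2/(Cs)}.$$

The average of $\rho^{-5/2}$ over $B_\sigma(y)$ is at most $C(\rho(y)+\sigma)^{-5/2}$. This is clear if $\sigma\le\rho(y)/2$. Otherwise the ball has volume at least $c\sigma^3$ and lies in $B_{3\sigma}(y_0)$, over which $\rho^{-5/2}$ has integral at most $C\sigma^{1/2}$.

Summing over dyadic annuli and using volume doubling, we obtain
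$$\int_N\big(p_s+\sqrt s\,|\nabla_yp_s|\big)(y,y')\,\rho(y')^{-5/2}\,dy'\le C\big(\rho(y)+\sqrt s\big)^{-5/2}.$$
Integration in $s$ gives $|\varphi|\le C\rho^{-1/2}$ and $|d\varphi|\le C\rho^{-3/2}$. The equation holds weakly, so Schauder estimates bound $\|\varphi\|_{2,1}$.

Finally, let $\chi$ be a bump function of integral $1$ near $y$, with uniform $C^1$ bounds. Then
$$\Big|\frac d{dt}\int\chi\varphi\Big|=\Big|\int\chi b-\langle d\chi,d\varphi\rangle\Big|\le C\rho(y)^{-3/2}.$$
Together with the gradient bound, this shows that $\varphi$ has oscillation at most $C\rho(y)^{-3/2}$ on $B_2(y)\times[t-2,t]$. Schauder estimates for $\varphi$ minus a constant give the Hölder bound on $d\varphi$. ∎

For $d=2$ and $|s|\le1$, let $c_s$ be the pullback of $g_B$ by the time-$s$ flow of $X$:
$$c_s=\frac{4|dz|^2}{e^{-s}+|z|^2}=e^{2\mu(x,s)}g_B,\qquad2\mu=-\log\big(1+(e^{-s}-1)e^{-f}\big).$$
Put $S(s)=c_s-g_B$. Then $S(0)=0$ and $S'(0)=R_Bg_B$. The function $\mu$, the tensor $S$, and all their derivatives in $(x,s)$ are $O(e^{-f})$.

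**Lemma 5.** *For a function $\varphi(y,t)$ with $|\varphi|\le1$,*
$$(\partial_t-L)S(\varphi)-Q(S(\varphi))=(\partial_t\varphi-\Delta_N\varphi)\,S'(\varphi)-D(\varphi),$$
*where*
$$D(\varphi)=2\mu_{ss}(x,\varphi)\,|d\varphi|^2c_\varphi+4\mu_s(x,\varphi)^2\,d\varphi\otimes d\varphi .$$

*Proof.* The left side is $\partial_tg-E(g)$ for $g=c+g_N$, where $c=e^{2u}g_B$ and $u=\mu(x,\varphi(y,t))$. Use Latin indices on $B$ and Greek indices on $N$. The nonzero mixed Christoffel symbols are $\Gamma^\beta_{ij}=-u^\beta c_{ij}$ and $\Gamma^i_{j\beta}=u_\beta\delta^i_j$. Since $d=2$, the $B$-component of $W(g)$ vanishes, and $W(g)=-2\nabla^Nu$. Direct computation gives:

| component | $\operatorname{Ric}(g)$ | $\mathcal L_Wg$ |
|---|---|---|
| $ij$ | $\operatorname{Ric}(c)-(\Delta_Nu+2\lvert d_Nu\rvert^2)c$ | $-4\lvert d_Nu\rvert^2c$ |
| $i\beta$ | $-\partial_i\partial_\beta u$ | $-2\partial_i\partial_\beta u$ |
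| $\beta\gamma$ | $-2(\nabla_N^2u+d_Nu\otimes d_Nu)$ | $-4\nabla_N^2u$ |

Also $\mathcal L_Xg=2\operatorname{Ric}(c)$, because each $c_s$ is a soliton with the same field $X$. Hence
$$\partial_tg-E(g)=2(\partial_tu-\Delta_Nu)\,c-4\,d_Nu\otimes d_Nu .$$
Now apply the chain rule and $S'(s)=2\mu_sc_s$. ∎

## 4. From linear waves to Ricci flows

**Proposition 6.** *There is $\varepsilon_0>0$ such that to each $U\in\mathcal U$ with $\|U\|\le\varepsilon_0$ one can assign a smooth solution $\tilde g_U$ of (2) on $M\times\mathbb R$, with the following properties.*

**(a)** *We have $\|\tilde g_U-\bar g-Uk\|_{2,w_0}\le C\|U\|^2$ and $\frac12\bar g\le\tilde g_U\le2\bar g$. All derivatives of $\tilde g_U$ are bounded, uniformly in $U$.*

**(b)** *The map $U\mapsto\tilde g_U$ commutes with time translations and with pullback by $O(d)$.*

**(c)** *If $\|U_j\|\le\varepsilon_0$ and $U_j\to U$ locally uniformly, then $\tilde g_{U_j}\to\tilde g_U$ in $C^\infty_{\rm loc}$.*

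*Proof.* Let $F$ be a symmetric tensor with small norm $\|F\|:=\|F\|_{0,w}$. Put $b=\ell(F)$ and let $\varphi$ be given by Lemma 4. Let $v$ be the solution, given by Lemma 3, of
$$(\partial_t-L)v=F-b\,R_Bg_B .$$
If $d\ge3$, all terms involving $b$, $\varphi$, $S$ or $D$ are understood to be zero. Set
$$h=Uk+S(\varphi)+v.$$
By (4) and Lemma 5, $(\partial_t-L)h-Q(h)=F-\mathcal N(U,F)$, where
$$\mathcal N(U,F)=\big[Q(h)-Q(S(\varphi))\big]-b\,\big(S'(\varphi)-S'(0)\big)+D(\varphi).$$
So we need a fixed point of $\mathcal N(U,\cdot)$. We estimate its three terms.

The first term equals $\mathcal B(j^2S(\varphi),j^2h)\cdot j^2(Uk+v)$. Here $\mathcal B$ is the average of the derivative of $Q$ along the segment joining the two jets; it is smooth and $\mathcal B(0,0)=0$. We have
$$\|S(\varphi)\|_{2,w_0}+\|h\|_{2,w_0}+\|Uk+v\|_{2,w_1}\le C(\|U\|+\|F\|).$$
So the first term is a product of two small factors with weights $w_0$ and $w_1$, and $w_0w_1=w$.

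The second term is a product of two factors of size $O(\|F\|)$, with weights $\rho^{-5/2}$ and $e^{-f}$. The third is quadratic in $d\varphi$ with coefficients $O(e^{-f})$. By Lemma 4 it has weight $e^{-f}\rho^{-3}\le w$.

Each of these factors is a Lipschitz function of $F$ in the norm indicated. Hence, for small $U,F,F'$,
$$\|\mathcal N(U,F)\|\le C(\|U\|+\|F\|)^2,$$
$$\|\mathcal N(U,F)-\mathcal N(U,F')\|\le C(\|U\|+\|F\|+\|F'\|)\,\|F-F'\| .$$
For small $\varepsilon_0$, the map $\mathcal N(U,\cdot)$ is thus a $\frac12$-contraction of the ball $\{\|F\|\le\varepsilon_0\}$. Its unique fixed point $F_U$ satisfies $\|F_U\|\le2\|\mathcal N(U,0)\|\le C\|U\|^2$.

Put $\tilde g_U=\bar g+h$. Equation (2) is uniformly parabolic with scalar principal part, so Schauder bootstrapping gives smoothness and uniform bounds on all derivatives. This proves (a).

Every operation above commutes with $O(d)$ and with time translation, and the ball is invariant under them. So (b) follows from uniqueness of the fixed point.

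For (c), every subsequence of $F_{U_j}$ has a further subsequence converging locally uniformly to some $F$ in the ball. The corresponding $b_j$ and $\varphi_j$ converge to those of $F$ by dominated convergence. The $v_j$ converge to that of $F$ by the bounds and the uniqueness in Lemma 3. The uniform Hölder bounds make the spatial 2-jets of $U_j,\varphi_j,v_j$ converge locally uniformly. Hence $F=\mathcal N(U,F)$, so $F=F_U$. The derivative bounds in (a) now give smooth convergence. ∎

The field $X+W(\tilde g_U(t))$ is bounded. So its negative generates diffeomorphisms $\Phi_t$, $t\in\mathbb R$, with $\Phi_0=\mathrm{id}$. Then
$$g_U(t)=\Phi_t^*\tilde g_U(t)$$
is a complete eternal Ricci flow with bounded curvature, and (c) also holds for $g_U$. By (b), the diffeomorphisms belonging to the translate $U(\cdot,\cdot+T)$ are $\Phi_{t+T}\circ\Phi_T^{-1}$. Therefore
$$g_U(t+T)=\Phi_T^*\,g_{U(\cdot,\cdot+T)}(t). \tag{6}$$

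Next we detect $U$ by geometric invariants. Let $\nu(g)$ be minus the smallest eigenvalue of $\operatorname{Ric}(g)$ with respect to $g$. This is a continuous function on $M$. Put
$$V=\partial_tU-XU=\Delta_BU+\tfrac15U .$$

**Lemma 7.** *Uniformly on $M\times\mathbb R$,*
$$R(\tilde g_U)=R_B+O(\|U\|^2),\qquad\nu(\tilde g_U)=\tfrac12\lambda_{\max}(Vk)+O(\|U\|^2).$$

*Proof.* The tensor $Uk$ is trace-free and divergence-free on $M$, and $\operatorname{Ric}(\bar g)\circ k=0$. So the first variation of the Ricci tensor in the direction $Uk$ is
$$-\tfrac12(\Delta+2\operatorname{Rm}*)(Uk)=-\tfrac12Vk.$$
Identify tensors with endomorphisms using $\bar g$. By Proposition 6(a),
$$\tilde g_U^{-1/2}\operatorname{Ric}(\tilde g_U)\,\tilde g_U^{-1/2}=\operatorname{Ric}(g_B)\oplus\big(-\tfrac12Vk\big)+O(\|U\|^2).$$
The first block is positive and the second is trace-free. Eigenvalues of symmetric endomorphisms are Lipschitz functions, so both formulas follow. ∎

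For $\xi\in(0,1)$ and a metric $g$ with bounded curvature and $\sup R>0$, define
$$\Theta_\xi(g)=\frac{\sup\{\nu(g)(p):R(p)\ge(1-\xi)\sup R\}}{\sup R}.$$
This number is invariant under diffeomorphisms and scaling.

**Lemma 8.** *For every $\sigma>0$ there are $\xi,\varepsilon_1>0$ such that, whenever $\|U\|\le\varepsilon_1$ and $\partial_tU(o,t)\ge0$,*
$$|\Theta_\xi(g_U(t))-\partial_tU(o,t)|\le\sigma\|U\|.$$

*Proof.* We may work with $\tilde g_U(t)$. By Lemma 7, $\sup R=1+O(\|U\|^2)$. If $\|U\|$ is small in terms of $\xi$, the set in the definition of $\Theta_\xi$ contains $\{o\}\times N$ and lies in $\{R_B\ge1-2\xi\}\times N$. By (1), the set $\{R_B\ge1-2\xi\}$ lies in a ball about $o$ whose radius $r_\xi$ tends to $0$ with $\xi$.

We have $|\nabla V|\le C\|U\|$, and $V(o,t)=\partial_tU(o,t)\ge0$ because $X(o)=0$. By Lemma 7 and the normalization of $k$,
$$|\Theta_\xi(g_U(t))-\partial_tU(o,t)|\le Cr_\xi\|U\|+C\|U\|^2.$$
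Choose $\xi$ first and then $\varepsilon_1$. ∎

## 5. Oscillating solutions of the linear equation

Let $x_1,\dots,x_d$ be normal coordinates on $B$ at $o$. Put $Y_0=1$ and $Y_1=(x_1+ix_2)/r$. For $l\in\{0,1\}$, the function $u(r)Y_le^{i\omega t}$ solves the equation in (3) exactly when
$$u''+\Big((d-1)\frac{\psi'}\psi+f'\Big)u'+\Big(\frac15-i\omega-\frac{l(d-1)}{\psi^2}\Big)u=0. \tag{7}$$
The point $r=0$ is a regular singular point with exponents $l$ and $2-d-l$. Let $u_{l,\omega}=r^l(1+O(r^2))$ be the Frobenius solution. It is entire in $\omega$. The function $r^{-l}u_{l,\omega}$ is even and analytic near $0$, so $u_{l,\omega}Y_l$ is smooth on $B$.

**Lemma 9.** *For $\omega\in[-\frac1{20},\frac1{20}]$ and $j=0,1,2$, we have $|\partial_\omega^ju_{l,\omega}|\le Ce^{-f/4}$.*

*Proof.* Write (7) as a first-order system for $(u,u')$. As $r\to\infty$, its matrix converges, uniformly in $\omega$, to a constant matrix $\mathsf A_\omega$ with eigenvalues
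$$-\tfrac12\pm\sqrt{\tfrac1{20}+i\omega}.$$
For real $\omega$ with $|\omega|\le\frac1{20}$,
$$\Big(\operatorname{Re}\sqrt{\tfrac1{20}+i\omega}\Big)^2=\tfrac12\Big(\tfrac1{20}+\big|\tfrac1{20}+i\omega\big|\Big)\le\frac{1+\sqrt2}{40}<\frac1{16}.$$
So there are $\delta'>0$ and a compact complex neighbourhood of this interval on which $\|e^{r\mathsf A_\omega}\|\le Ce^{-(1/4+\delta')r}$.

Choose $r_0$ so that, for $r\ge r_0$, the matrix of the system is within $\delta'/C$ of $\mathsf A_\omega$. Variation of constants and Gronwall's inequality give
$$|u_{l,\omega}|\le C'e^{-r/4}\le C'e^{-f/4}$$
for $\omega$ in that neighbourhood. Cauchy's estimates bound the $\omega$-derivatives. ∎

## 6. Proofs of the theorems

For $n\ge6$, take $d=n-4$ and $N$ Schwarzschild. For the Addendum, take instead $d=n-5\ge3$ and $N$ Böhm's manifold. In both cases $M=\mathbb R^{n-2}\times S^2$.

### Proof of Theorem A

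Fix $\omega\in(0,\frac1{20}]$, put $T=2\pi/\omega$, and let
$$U=\varepsilon\operatorname{Re}\big(u_{0,\omega}(r)e^{i\omega t}\big).$$
By Lemma 9, $U\in\mathcal U$ and $\|U\|\le C_0\varepsilon$. Since $U$ is $T$-periodic, (6) gives $g_U(t+T)=\Phi_T^*g_U(t)$ for small $\varepsilon$. This is assertion 1.

We have $\partial_tU(o,0)=0$ and $\partial_tU(o,3T/4)=\varepsilon\omega$. Apply Lemma 8 with $\sigma=\omega/(3C_0)$. For small $\varepsilon>0$,
$$\Theta_\xi(g_U(0))\le\frac{\varepsilon\omega}3<\frac{2\varepsilon\omega}3\le\Theta_\xi(g_U(3T/4)).$$
This proves assertion 2.

Finally, $|\operatorname{Rm}(\bar g)|^2=|\operatorname{Rm}(g_B)|^2+|\operatorname{Rm}(g_N)|^2$. Each summand has a positive maximum and tends to zero at infinity in its own factor. So outside a compact subset of $M$, the sum stays a definite amount below its maximum. For small $\varepsilon$ the same holds for $\tilde g_U(t)$, uniformly in $t$. Since $\tilde g_U$ is periodic, its curvature attains a maximum on $M\times\mathbb R$. This proves assertion 3. ∎

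### Proof of Theorem B

Let $\omega=\frac1{20}$, $u=u_{1,\omega}$ and $U_*=\operatorname{Re}(uY_1e^{i\omega t})\in\mathcal U$. Let $A_s$ be rotation through the angle $\omega s$ in the $(x_1,x_2)$-plane, and let $K$ be its generator. Then $U_*(x,t+s)=U_*(A_sx,t)$.

Put $g_\varepsilon=\tilde g_{\varepsilon U_*}(0)$. By Proposition 6(b), $\tilde g_{\varepsilon U_*}(t)=A_t^*g_\varepsilon$. Equation (2) at $t=0$ therefore reads
$$2\operatorname{Ric}(g_\varepsilon)=\mathcal L_{Z_\varepsilon}g_\varepsilon,\qquad Z_\varepsilon=X+W(g_\varepsilon)-K.$$
So $g_\varepsilon$ is a complete steady soliton with bounded curvature. The field $Z_\varepsilon$ is complete, because $K$ preserves the proper Lipschitz function $r+\rho$ and $X+W(g_\varepsilon)$ is bounded. As $\varepsilon\to0$, we have $g_\varepsilon\to\bar g$ and $Z_\varepsilon\to X-K$ in $C^\infty_{\rm loc}$.

We claim that $g_\varepsilon$ is non-gradient for all small $\varepsilon>0$. Suppose instead that $\operatorname{Ric}(g_\varepsilon)=\nabla^2_{g_\varepsilon}F_\varepsilon$ along a sequence $\varepsilon\to0$.

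*Step 1: $\nabla^{g_\varepsilon}F_\varepsilon\to X$ in $C^\infty_{\rm loc}$.* Fix $p_0\in M$ and put $G_\varepsilon=F_\varepsilon-f$, normalized to vanish at $p_0$. By (1), $\nabla^2_{g_\varepsilon}G_\varepsilon\to0$ in $C^\infty_{\rm loc}$. So it suffices to show that $a_\varepsilon=|dG_\varepsilon|(p_0)$ tends to $0$.

If it does not, a subsequence of $G_\varepsilon/a_\varepsilon$ converges to a nonconstant function $G$ with zero Hessian on $(M,\bar g)$. The parallel field $\nabla G$ lies in the kernel of $\operatorname{Ric}(\bar g)$, so it is tangent to $N$. Its flow acts on $N$ by isometries. Every orbit leaves all compact sets, since $G$ grows linearly along it. The function $|\operatorname{Rm}(g_N)|$ is constant on orbits and tends to zero at infinity, so $N$ is flat. This is a contradiction.

*Step 2: rotational symmetry of the limit.* The fields $\nabla^{g_\varepsilon}F_\varepsilon-Z_\varepsilon$ are Killing for $g_\varepsilon$. By Step 1 they converge to $K$, so their flows converge locally uniformly to $A_s$. These flows preserve $\nu(g_\varepsilon)/\varepsilon$. By Lemma 7, this function converges uniformly to $\frac12\lambda_{\max}(V_*k)$, where
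$$V_*=\operatorname{Re}\big((i\omega u-f'u')Y_1\big).$$
Hence $\lambda_{\max}(V_*k)$ is invariant under every $A_s$.

*Step 3: contradiction.* Choose $y$ with $k(y)\ne0$. Since $k$ is trace-free, $\lambda_{\max}(V_*(x)k(y))=0$ if and only if $V_*(x)=0$. The function $V_*$ is odd under the half turn, so it vanishes somewhere on each orbit of $A_s$. By Step 2 it vanishes identically.

Thus $f'u'=i\omega u$, which makes $|u|$ constant on $(0,\infty)$. This contradicts $u=r(1+O(r^2))$. ∎

### Proof of Theorem C

Choose a real Schwartz function $\chi$ with $\chi(0)=1$ whose Fourier transform is supported in $[-\pi/T_0,\pi/T_0]$. Put
$$\beta(t)=\frac{T_0}{2\pi}\sin\Big(\frac{2\pi t}{T_0}\Big)\,\frac{\sin(\pi t/T_0)}{\pi t/T_0}\,\chi(t).$$
Then $\beta$ is Schwartz, and $\hat\beta$ is supported in $[-4\pi/T_0,4\pi/T_0]=[-\frac1{20},\frac1{20}]$. Also $\beta'(0)=1$, and $\beta'(jT_0)=0$ for all integers $j\ne0$. Define
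$$U^\beta(x,t)=\operatorname{Re}\frac1{2\pi}\int\hat\beta(\omega)\,u_{0,\omega}(r)\,e^{i\omega t}\,d\omega .$$
This solves (3), and $U^\beta(o,t)=\beta(t)$. Lemma 9 and two integrations by parts give $|U^\beta|\le Ce^{-f/4}(1+t^2)^{-1}$. Hence
$$U_a(x,t)=\varepsilon\sum_{j\in\mathbb Z}a_j\,U^\beta(x,t-jT_0)$$
lies in $\mathcal U$ and depends continuously on $a$ in the locally uniform topology. It satisfies
$$\|U_a\|\le C_0m\varepsilon,\qquad U_a(\cdot,\cdot+T_0)=U_{\tau a},\qquad\partial_tU_a(o,jT_0)=\varepsilon a_j .$$

For small $\varepsilon$, put $g_a=g_{U_a}$. Assertion 1 follows from Proposition 6(c) and (6). Assertion 2 follows from Lemma 8 with $\sigma=1/(3C_0m)$. For assertion 3, choose $a$ so that every finite word occurs in $(a_j)_{j\ge0}$ infinitely often. Every sequence $a'$ is then a limit of $\tau^{j_i}a$ with $j_i\to\infty$, and assertion 1 applies. ∎

### Proof of the Addendum

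Let $d\ge3$ and let $N$ be Böhm's manifold. By Proposition 6(a), $|R(\tilde g_U)-R_B|\le C\|U\|e^{-f/4}$. Since $R_B\asymp(1+r)^{-1}$, we get $R(\tilde g_U)\ge c(1+r)^{-1}$ for small $\|U\|$.

Suppose that $|\operatorname{Rm}(\tilde g_U(t))|\le\sigma^{-2}$ on a ball of radius $\sigma$ centred at $(x,y)$. Evaluating at the centre gives $\sigma^2\le C(1+r(x))$.

Since $\psi\asymp\sqrt r$, the ball in $B$ of radius $\sqrt{1+r(x)}$ about $x$ has volume at least $c(1+r(x))^{d/2}$. By Bishop–Gromov, $\operatorname{Vol}B_{\sigma/4}(x)\ge c\sigma^d$. The manifold $N$ is Ricci-flat with Euclidean volume growth, so $\operatorname{Vol}B_{\sigma/4}(y)\ge c\sigma^5$.

Because $\frac12\bar g\le\tilde g_U\le2\bar g$, the given ball contains the product of these two balls. Its volume is therefore at least $\kappa\sigma^n$, with $\kappa>0$ independent of the centre, the radius, $t$ and $U$. ∎
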